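\documentclass{article}
\usepackage[letterpaper,margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\newcommand{\R}{\mathbb{R}}
\newcommand{\tr}{\operatorname{tr}}

\title{The second Dirichlet eigenvalue is simple on all but one affine image\\ of every planar convex domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every bounded convex planar domain has exactly one affine image, up to similarity, whose second Dirichlet eigenvalue is double. We also determine the second spectral gap up to universal constants: $\lambda_3-\lambda_2$ is comparable to $\lambda_2-\lambda_1$ times the distortion of the affine map to this exceptional shape. No smoothness or symmetry is assumed, and the estimate is uniform for collapsing domains. For triangles this gives a quantitative form of a conjecture of Laugesen and Siudeja, which Endo and Liu proved by verified computation. Our proof does not use a computer.
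\end{abstract}

\section{Introduction}

A basic problem of spectral geometry is to recognize from the shape of a membrane when two of its frequencies coincide. The first Dirichlet eigenvalue is always simple, so the problem begins with the second one. In this paper we solve it for planar convex domains. Our starting point is the following conjecture of Laugesen and Siudeja.

\begin{conj}[Conjecture 6.47 of \cite{henrot}]\label{conj}
If a triangle $T$ is not equilateral, then $\lambda_2(T)<\lambda_3(T)$.
\end{conj}

Endo and Liu confirmed it with computer assistance, treating nearly degenerate triangles in \cite{EL1} and the remaining ones in \cite{EL2}. The triangles are the affine images of a single domain. Their theorem therefore says that one particular affine class contains exactly one shape with a double second eigenvalue. We show that every affine class of convex domains has this property. Throughout, a \emph{convex domain} is a nonempty bounded open convex subset of $\R^2$.

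\begin{theorem}\label{thm:unique}
For every convex domain $\Omega$ there is a unique symmetric positive definite matrix $S_\Omega$ with $\det S_\Omega=1$ and
\[
\lambda_2(S_\Omega\Omega)=\lambda_3(S_\Omega\Omega).
\]
Thus, for invertible $A$, the eigenvalue $\lambda_2(A\Omega)$ is simple unless $A=tOS_\Omega$ with $t>0$ and $O$ orthogonal. The matrix $S_\Omega$ depends continuously on $\Omega$ in the Hausdorff metric.
\end{theorem}

Let $s_-\le s_+$ be the eigenvalues of $S_\Omega$, and define the \emph{distortion} $\delta(\Omega):=1-s_-/s_+\in[0,1)$. This number governs the size of the second gap.

\begin{theorem}\label{thm:gap}
There is a universal constant $C$ such that every convex domain satisfies
\begin{equation}\label{eq:gap}
C^{-1}\delta(\Omega)\le\frac{\lambda_3(\Omega)-\lambda_2(\Omega)}{\lambda_2(\Omega)-\lambda_1(\Omega)}\le C\,\delta(\Omega).
\end{equation}
\end{theorem}

With the fundamental gap theorem $\lambda_2-\lambda_1\ge3\pi^2/D^2$ of Andrews and Clutterbuck \cite{AC}, where $D$ is the diameter, this gives $\lambda_3-\lambda_2\ge 3\pi^2C^{-1}\delta/D^2$. Uniqueness also identifies the exceptional shape in many classes.

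\begin{corollary}\label{cor:sym}
If $\Omega$ is a convex domain with $\lambda_2=\lambda_3$, then every affine map of $\Omega$ onto itself is an isometry. In particular, $\lambda_2$ is simple on every non-equilateral triangle, non-square parallelogram, non-isosceles trapezoid and non-circular ellipse, and on every non-regular affine image of a regular polygon.
\end{corollary}

Several lines of work precede these results. Lin \cite{Lin} proved that $\lambda_2$ has multiplicity at most two on smooth convex domains; see \cite{simply} for simply connected domains and \cite{CLZ} for higher dimensions. The nodal line of a second eigenfunction on a convex domain was studied by Melas \cite{Melas} and Alessandrini \cite{Ale}. These works restrict the eigenspace, but do not say which domains have a double eigenvalue. Answers to that question were available in special families, such as isosceles triangles \cite{LS}, all triangles \cite{EL1,EL2} and ellipses \cite{LZ}.

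The rule of von Neumann and Wigner \cite{vNW} predicts that double eigenvalues are isolated in a typical two-parameter family. Berry and Wilkinson \cite{BW} located such points numerically for triangles, and Hillairet and Judge \cite{HJ} proved that almost every triangle has simple spectrum. An affine class is a two-parameter family of shapes, and Theorem~\ref{thm:unique} shows that for $\lambda_2$ the prediction holds in every convex class, with exactly one point.

Collapsing domains were analyzed by reduction to a one-dimensional Schr\"odinger operator in \cite{Jer,FS,OB,EL1}. We use the same reduction, with the length scale introduced by Jerison \cite{Jer}.

\medskip

The main new step is the following statement. For any two nonzero second eigenfunctions $u,v$ of a convex domain,
\begin{equation}\label{eq:key}
M(u,v):=\int_\Omega\bigl(\nabla u\,\nabla v^{T}+\nabla v\,\nabla u^{T}\bigr)\,dx\ \ne\ 0 .
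\end{equation}
It implies that Arnold's transversality hypothesis \cite{CdV} holds for $\lambda_2$ even when only affine deformations are allowed. We prove \eqref{eq:key} by playing Rellich's identity against the sign changes of the normal derivatives. Lin \cite{Lin} used this idea for dilations and two sign changes. Here there are four sign changes, and an affine vector field matching them need not exist. When it does not, we combine three Rellich identities with the monotonicity of $v/u$ along the boundary. The argument relies on the product form that Hadamard's shape derivative takes under the Dirichlet condition.

\medskip

Section 2 collects the boundary identities and sign properties of second eigenfunctions. Section 3 proves \eqref{eq:key}. Section 4 bounds the gap on collapsing domains. Section 5 proves the main results by deforming $\Omega$ to a disk, and Section 6 concludes. Two technical lemmas are proved in the appendix.

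\section{Preliminary}

Let $\Omega$ be a convex domain with Dirichlet eigenvalues $0<\lambda_1<\lambda_2\le\lambda_3\le\cdots$. Let $u_1>0$ be a first eigenfunction and $E$ the eigenspace of $\lambda_2$. The $L^2$ inner product is written $\langle\cdot,\cdot\rangle$. Eigenfunctions are continuous on $\overline\Omega$ and belong to $H^2(\Omega)$ \cite[Thm.~3.2.1.2]{Gri}.

The outer unit normal $\nu$ is defined off a countable subset of $\partial\Omega$ and is continuous where it is defined. Inequalities involving $\nu$ are understood almost everywhere. For $p,q\in\partial\Omega$, we write $(p,q)$ for the open counterclockwise arc from $p$ to $q$, which is empty if $p=q$. Put
\[
d\sigma:=(\partial_\nu u_1)^2\,ds .
\]

\begin{lemma}\label{lem:quot}
The measure $\sigma$ is positive on every nonempty arc. For $u\in E\setminus\{0\}$, the \emph{quotient} $f=u/u_1$ extends continuously to $\overline\Omega$, and:
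\begin{description}
\item[(i)] $\partial_\nu u=f\,\partial_\nu u_1$ almost everywhere on $\partial\Omega$;
\item[(ii)] $f$ does not vanish identically on any nonempty arc;
\item[(iii)] there are no four boundary points, in cyclic order, at which $f$ has the strict signs $+,-,+,-$.
\end{description}
\end{lemma}

\begin{proof}
See the appendix.
\end{proof}

By (iii), either $f$ has one weak sign on $\partial\Omega$, or two distinct points divide $\partial\Omega$ into an arc where $f\ge0$ and an arc where $f\le0$. In the second case we say that $f$ \emph{changes sign} at these two points.

We use the following consequence of (ii). Let $f,g$ be quotients of nonzero elements of $E$, let $J$ be an arc, and let $V$ be a continuous vector field. Then
\begin{equation}\label{eq:pos}
V\cdot\nu\not\equiv0\ \text{on }J\quad\Longrightarrow\quad\int_J|fg\,V\cdot\nu|\,d\sigma>0 .
\end{equation}
Indeed, $|V\cdot\nu|$ is bounded away from zero on some subarc, and $|fg|$ is bounded away from zero on a smaller one.

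\begin{lemma}[Rellich's identity \cite{Rel}]\label{lem:rellich}
Let $u,v\in E$ have quotients $f,g$, and let $V(x)=Bx+b$. Then
\begin{equation}\label{eq:rellich}
\int_{\partial\Omega}fg\;V\cdot\nu\,d\sigma=\tr\bigl(B\,M(u,v)\bigr),\qquad\text{and}\qquad \tr M(u,v)=2\lambda_2\langle u,v\rangle .
\end{equation}
\end{lemma}

\begin{proof}
Put $m=\nabla u\cdot\nabla v-\lambda_2uv$. Its integral over $\Omega$ vanishes, which is the second identity. The field
\[
X=(V\cdot\nabla u)\nabla v+(V\cdot\nabla v)\nabla u-mV
\]
belongs to $W^{1,1}(\Omega)$ and has divergence $(B+B^T)\nabla u\cdot\nabla v-m\tr B$. The traces of $\nabla u$ and $\nabla v$ are normal to $\partial\Omega$, so $X\cdot\nu=\partial_\nu u\,\partial_\nu v\;V\cdot\nu$. Apply the divergence theorem and Lemma~\ref{lem:quot}(i).
\end{proof}

It is convenient to describe affine images on a fixed domain. Let $\mathcal K$ be the set of convex domains with the Hausdorff metric, and $\mathcal P$ the set of symmetric positive definite $2\times2$ matrices. For $K\in\mathcal K$ and $G\in\mathcal P$, let $\lambda_k(K,G)$ be the $k$-th eigenvalue of
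\[
a_G(u,v):=\int_K G\nabla u\cdot\nabla v\,dx,\qquad u,v\in H^1_0(K),
\]
relative to $\langle\cdot,\cdot\rangle$. A change of variables gives
\begin{equation}\label{eq:change}
\lambda_k(AK)=\lambda_k\bigl(K,(A^TA)^{-1}\bigr).
\end{equation}
Functions in $H_0^1(K)$ are extended by zero to $\R^2$.

\begin{lemma}\label{lem:cont}
Each $\lambda_k$ is continuous on $\mathcal K\times\mathcal P$. Near a point where $\lambda_3<\lambda_4$, the span of the second and third eigenfunctions has an $L^2$-orthonormal basis that depends continuously on $(K,G)$ in $H^1(\R^2)$.
\end{lemma}

\begin{proof}
See the appendix.
\end{proof}

\section{Splitting of a double eigenvalue under affine maps}

We first ask which sign patterns the normal component of an affine vector field can realize. We then apply the answer to the left-hand side of \eqref{eq:rellich}.

\subsection{Affine vector fields with prescribed signs}

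\begin{lemma}\label{lem:fields}
Let $\Omega$ be a convex domain.
\begin{description}
\item[(i)] For distinct $p,q\in\partial\Omega$ there is a field $V(x)=\beta x+b$, with $\beta\in\R$, such that $V\cdot\nu\not\equiv0$, $V\cdot\nu\ge0$ on $(p,q)$, and $V\cdot\nu\le0$ on $(q,p)$.
\item[(ii)] Let $p_1,\dots,p_4\in\partial\Omega$ be distinct and in counterclockwise order. Put $J_i=(p_i,p_{i+1})$, with indices modulo $4$. Then at least one of the following holds.
\begin{description}
\item[(A)] There is an affine field $V$ with $V\cdot\nu\not\equiv0$, $V\cdot\nu\ge0$ on $J_1\cup J_3$, and $V\cdot\nu\le0$ on $J_2\cup J_4$.
\item[(B)] After a cyclic relabeling, there are an arc $\Gamma=(q_1,q_2)\subset J_4$, a unit vector $e$, a nonconstant affine function $\ell$ and a number $\ell_0\ge0$ such that
\begin{align}
&e\cdot\nu\ge0\ \text{on }\Gamma,&&e\cdot\nu\le0\ \text{on }\partial\Omega\setminus\Gamma,\label{eq:B1}\\
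&\ell\le0\ \text{on }J_2,&&\ell\ge0\ \text{on }J_1\cup J_3\cup J_4,\label{eq:B2}\\
&\ell\ge\ell_0\ \text{on }\Gamma,&&\ell\le\ell_0\ \text{on }(p_4,q_1)\cup(q_2,p_1).\label{eq:B3}
\end{align}
\end{description}
\end{description}
\end{lemma}

\begin{proof}
Assume first that $\partial\Omega$ is smooth with positive curvature.

For (i), if the tangent lines at $p$ and $q$ meet at a point $z$, take $V=\pm(z-x)$. If they are parallel, take a constant vector along them. In both cases $V\cdot\nu$ vanishes only at $p$ and $q$, and changes sign there.

\smallskip
For (ii), suppose first that the normal turns by less than $\pi$ along every $J_i$. Let $z_i$ be the intersection of the tangent lines at the ends of $J_i$. Then $(z_i-x)\cdot\nu$ is positive on $J_i$ and negative on the other three arcs. The affine function
\[
\ell_i(x)=\det(x-p_i,\;p_{i+1}-p_i)
\]
has the same signs. Hence each of the quadratic fields
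\[
V_i(x)=(-1)^i\,\ell_i(x)\,(z_{i+2}-x)
\]
has $V_i\cdot\nu>0$ on $J_1\cup J_3$ and $V_i\cdot\nu<0$ on $J_2\cup J_4$.

The diagonals of the quadrilateral $p_1p_2p_3p_4$ cross. So there are $a_i>0$ with $a_1+a_3=a_2+a_4=1$ and $a_1p_1+a_3p_3=a_2p_2+a_4p_4$. It follows that
\[
\sum_{i=1}^4(-1)^ia_ia_{i+1}(p_{i+1}-p_i)=a_1p_1+a_3p_3-a_2p_2-a_4p_4=0 .
\]
The quadratic part of $V_i$ is $-(-1)^i\det(x,p_{i+1}-p_i)\,x$. Therefore $V=\sum_i a_ia_{i+1}V_i$ is affine, and (A) holds.

\smallskip
Otherwise, relabel so that the normal turns by at least $\pi$ along $J_4$. Take $\ell=-\ell_2$, which satisfies \eqref{eq:B2}. Consider the arcs $\Gamma=(q_1,q_2)\subset J_4$ along which the normal turns by exactly $\pi$. They form a continuous family, beginning with $q_1=p_4$ and ending with $q_2=p_1$. For each of them, \eqref{eq:B1} holds with $e$ the counterclockwise unit tangent at $q_1$. By the intermediate value theorem, we can choose $\Gamma$ so that one of the following is true:
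\[
\ell(q_1)=\ell(q_2);\qquad q_1=p_4\ \text{and}\ \ell(q_1)>\ell(q_2);\qquad q_2=p_1\ \text{and}\ \ell(q_1)<\ell(q_2).
\]
Along $(p_3,p_2)$, which contains $J_4$, the function $\ell$ first increases and then decreases. Thus in all three cases \eqref{eq:B3} holds with $\ell_0=\min\{\ell(q_1),\ell(q_2)\}$. This gives (B).

\smallskip
For a general $\Omega$, choose smooth positively curved $\Omega_j\to\Omega$ and identify the boundaries by radial projection from a point of $\Omega$. The boundary points converge uniformly, and the normals converge wherever $\nu$ is defined. Normalize the coefficients of the fields $V$ to have unit norm, and scale $\ell$ and $\ell_0$ so that $|\nabla\ell|=1$. Along a subsequence, the same alternative holds with the same labeling, and all the data converge. The weak inequalities pass to the limit.

It remains to consider a limiting affine field $V\ne0$ with $V\cdot\nu\equiv0$. Then $V\cdot\nabla\mathbf 1_\Omega=0$ in distributions, so the flow of $V$ preserves $\Omega$. It therefore preserves the centroid and the ellipse of inertia of $\Omega$. In suitable affine coordinates the flow is then a nontrivial group of rotations, so $\Omega$ is an ellipse. For ellipses the lemma has already been proved.
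\end{proof}

\subsection{Non-vanishing of $M(u,v)$}

\begin{proposition}\label{prop:key}
If $\Omega$ is a convex domain and $u,v\in E\setminus\{0\}$, then $M(u,v)\ne0$.
\end{proposition}

\begin{proof}
Suppose that $M(u,v)=0$, and let $f,g$ be the quotients. By \eqref{eq:rellich}, $\langle u,v\rangle=0$, so $u$ and $v$ are linearly independent. Moreover,
\begin{equation}\label{eq:zero}
\int_{\partial\Omega}fg\;V\cdot\nu\,d\sigma=0,\qquad \int_{\partial\Omega}f^2\,e\cdot\nu\,d\sigma=\int_{\partial\Omega}g^2\,e\cdot\nu\,d\sigma=0
\end{equation}
for every affine field $V$ and every constant vector $e$.

\medskip
\textbf{Step 1: Four sign changes.}
Let $\tilde u,\tilde v\in E\setminus\{0\}$ be any orthogonal pair, with quotients $\tilde f,\tilde g$. The product $\tilde f\tilde g$ changes sign at the points where exactly one factor does, so at $0$, $2$ or $4$ points. In the first two cases there is a field $V=\beta x+b$ with $V\cdot\nu\not\equiv0$ and $\tilde f\tilde g\,V\cdot\nu\ge0$. In the first case take $V=\pm(x-x_0)$ with $x_0\in\Omega$, and in the second use Lemma~\ref{lem:fields}(i). By \eqref{eq:rellich}, the integral of $\tilde f\tilde g\,V\cdot\nu$ is $2\beta\lambda_2\langle\tilde u,\tilde v\rangle=0$, which contradicts \eqref{eq:pos}.

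So there are four sign changes. Since $\dim E\ge2$, every element of $E$ has a nonzero orthogonal partner. Hence
\begin{equation}\label{eq:both}
\text{the quotient of every nonzero element of $E$ takes both signs on $\partial\Omega$.}
\end{equation}

Apply Lemma~\ref{lem:fields}(ii) to the four points $p_i$ where $fg$ changes sign. Alternative (A) contradicts \eqref{eq:zero} and \eqref{eq:pos}, so (B) holds. Each of $f,g$ has a constant weak sign on each $J_i$, and exactly one of them changes sign at each $p_i$. After changing signs and exchanging $u$ and $v$ if necessary, we have
\[
f,g\ge0\ \text{on }J_4,\qquad f\le0\le g\ \text{on }J_1,\qquad fg\ge0\ \text{on }J_2,\qquad fg\le0\ \text{on }J_3 .
\]

\medskip
\textbf{Step 2: Monotonicity of the phase on $J_4$.}
For $t>0$ let $h_t=g-tf$, the quotient of $v-tu\ne0$. It is nonnegative on $J_1$, and positive somewhere on $J_1$ by Lemma~\ref{lem:quot}(ii).

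We claim that $g\le0\le f$ on $J_3$. If not, then $f\le0\le g$ on $J_3$, so $h_t$ is nonnegative and somewhere positive on $J_3$ as well. In this case $f$ changes sign at $p_1,p_4$ and $g$ at $p_2,p_3$, so $g\le0$ on $J_2$. Consider the two sets
\[
\{t>0: h_t<0\text{ somewhere on }J_2\},\qquad\{t>0: h_t<0\text{ somewhere on }J_4\}.
\]
Both are open. The first contains all small $t$ and the second all large $t$. They are disjoint by Lemma~\ref{lem:quot}(iii). Hence some $t>0$ lies in neither, and then $h_t\ge0$ on $\partial\Omega$. This contradicts \eqref{eq:both} and proves the claim.

Thus every $h_t$ is negative somewhere on $J_3$ and positive somewhere on $J_1$. At the points of $J_4$ where $(f,g)\ne(0,0)$, define
\[
\phi=\arg(f+ig)\in[0,\pi/2].
\]
Suppose that $x$ precedes $x'$ on $J_4$ and $\phi(x)>\phi(x')$. Take $t=\tan\theta$ with $\phi(x')<\theta<\phi(x)$. Then $h_t(x)>0>h_t(x')$, and together with suitable points of $J_3$ and $J_1$ this violates Lemma~\ref{lem:quot}(iii). So $\phi$ is nondecreasing along $J_4$.

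\medskip
\textbf{Step 3: A combination of the three identities.}
Since $e\cdot\nu>0$ on a set of positive length, \eqref{eq:B1} shows that $e\cdot\nu\not\equiv0$ on $\Gamma$. In particular $\Gamma$ is nonempty. Let $\phi_1=\inf_\Gamma\phi$ and $\phi_2=\sup_\Gamma\phi$. By Lemma~\ref{lem:quot}(ii), $\phi$ is not constant on $\Gamma$. Hence $0\le\phi_1<\phi_2\le\pi/2$, and $\kappa:=\sin(\phi_1+\phi_2)>0$. Put
\begin{align*}
P&=\sin\phi_1\sin\phi_2\,f^2+\cos\phi_1\cos\phi_2\,g^2\ \ge0,\\
W&=P-\kappa fg=(g\cos\phi_1-f\sin\phi_1)(g\cos\phi_2-f\sin\phi_2).
\end{align*}
On $J_4$ we have $W=(f^2+g^2)\sin(\phi-\phi_1)\sin(\phi-\phi_2)$. By Step 2, $W\le0$ on $\Gamma$ and $W\ge0$ on $(p_4,q_1)\cup(q_2,p_1)$. Now consider
\[
H:=\kappa\,fg\,\ell-\ell_0P=\kappa\,fg\,(\ell-\ell_0)-\ell_0W .
\]
Its sign is determined as follows.
\begin{itemize}
\item On $J_1\cup J_2\cup J_3$ we have $fg\,\ell\le0$ by \eqref{eq:B2}, so the first expression gives $H\le0$.
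\item On $(p_4,q_1)\cup(q_2,p_1)$, the second expression and \eqref{eq:B3} give $H\le0$.
\item On $\Gamma$, the second expression and \eqref{eq:B3} give $H\ge\ell_0|W|\ge0$.
\end{itemize}
By \eqref{eq:B1}, $H\,e\cdot\nu\ge0$ on all of $\partial\Omega$. On the other hand, \eqref{eq:zero} with $V=\ell e$ gives
\begin{equation}\label{eq:contra}
\int_{\partial\Omega}H\,e\cdot\nu\,d\sigma=0 .
\end{equation}

If $\ell_0>0$, the integral is at least $\ell_0\int_\Gamma|W\,e\cdot\nu|\,d\sigma$. This is positive by \eqref{eq:pos}, because $W$ is a product of two nonzero quotients.

If $\ell_0=0$, the integral equals $\kappa\int_{\partial\Omega}|fg\,\ell\,e\cdot\nu|\,d\sigma$. All but countably many chords of $\Omega$ parallel to $e$ have $e\cdot\nu\ne0$ at both ends, and at most one has $\ell=0$ at both ends. So $\ell\,e\cdot\nu\not\equiv0$, and \eqref{eq:pos} again shows that the integral is positive.

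In both cases we contradict \eqref{eq:contra}.
\end{proof}

Let $\mathrm{Sym}$ denote the space of real symmetric $2\times2$ matrices.

\begin{corollary}\label{cor:iso}
On a convex domain, $\dim E\le2$. If $\dim E=2$ and $e_1,e_2$ is a basis of $E$, then
\begin{equation}\label{eq:Q}
Q:\mathrm{Sym}\to\mathrm{Sym},\qquad Q(B)=\Bigl(\int B\nabla e_i\cdot\nabla e_j\,dx\Bigr)_{i,j=1,2}
\end{equation}
is an isomorphism.
\end{corollary}

\begin{proof}
Let $e_1,\dots,e_n\in E$ be linearly independent. For a symmetric $n\times n$ matrix $R$, put $\mathcal M(R)=\sum_{i,j}R_{ij}M(e_i,e_j)$. If $R\ne0$ is semidefinite, then $\tr\mathcal M(R)\neq0$ by \eqref{eq:rellich}. If $R$ is indefinite of rank two, then $R=ab^T+ba^T$ with $a,b\ne0$, and
\[
\mathcal M(R)=2M\Bigl(\sum a_ie_i,\sum b_ie_i\Bigr)\ne0
\]
by Proposition~\ref{prop:key}. So $\ker\mathcal M$ contains no nonzero matrix of rank at most two.

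For $n=3$, the kernel has dimension at least $6-3=3$. The determinant is an odd function on its unit sphere, so it vanishes somewhere, which is impossible. For $n=2$, the map $\mathcal M$ is injective, and so is its adjoint $2Q$.
\end{proof}

By \eqref{eq:change}, the corollary also holds for the second eigenspace of $a_G$ on $K$, for every $(K,G)\in\mathcal K\times\mathcal P$.

\section{Upper and lower bounds for the gap on collapsing domains}

Let $\eta(\Omega)$ be the minimal width of $\Omega$ divided by its diameter, and put
\[
\Theta(\Omega):=\frac{\lambda_3-\lambda_2}{\lambda_2-\lambda_1}.
\]

\begin{proposition}\label{prop:thin}
There are $\eta_0>0$ and $C_0$ such that $C_0^{-1}\le\Theta(\Omega)\le C_0$ for every convex domain with $\eta(\Omega)\le\eta_0$.
\end{proposition}

It suffices to show that every sequence $\Omega_j$ with $\eta(\Omega_j)\to0$ has a subsequence along which $\Theta$ tends to a positive finite limit. We often omit the index $j$.

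\subsection{The limiting one-dimensional problem}

After a similarity, $\Omega$ has minimal width $1$ and lies in the strip $0<y<1$. In a direction of minimal width, the two supporting lines are joined by a perpendicular segment in $\overline\Omega$. Thus
\[
\Omega=\{(x,y):x\in I,\ y_-(x)<y<y_+(x)\},
\]
where $h=y_+-y_-$ is concave, $\sup h=1$, and $|I|\to\infty$. Let $U=\pi^2(h^{-2}-1)$ on $I$ and $U=+\infty$ elsewhere. This function is convex, with infimum $0$.

The length of $\{U\le t\}$ is a positive, concave and nondecreasing function of $t>0$. So there is a unique $L=L_j$ such that $\{U\le L^{-2}\}$ has length $L$. By concavity, $\{h\ge1-\varepsilon\}$ has length at least $\varepsilon|I|$ for $0<\varepsilon<1$, and hence $L\to\infty$. Translate so that $\{U\le L^{-2}\}$ has endpoints $0$ and $L$, and put
\[
U_j(\xi)=L^2U(L\xi).
\]
Then $0\le U_j\le1$ on $(0,1)$, with infimum $0$, and $U_j>1$ outside $[0,1]$. Convexity gives
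\begin{equation}\label{eq:confine}
U_j(\xi)\ge\operatorname{dist}(\xi,[0,1]).
\end{equation}

Pass to a subsequence that converges in $[0,\infty]$ at every rational point. By convexity there is an open interval $J\supset(0,1)$ such that $U_j\to U_\infty$ locally uniformly on $J$ and $U_j\to\infty$ outside $\overline J$. Consider the form
\[
\mathcal E(v)=\int_J\bigl(v'^2+U_\infty v^2\bigr)\,d\xi
\]
on the functions $v\in H^1_0(J)$ for which it is finite. Truncation and mollification show that $C_c^\infty(J)$ is dense in this space. By \eqref{eq:confine}, the spectrum consists of eigenvalues $\mu_1\le\mu_2\le\cdots$.

These eigenvalues are simple. Indeed, two eigenfunctions for the same eigenvalue have a constant Wronskian, which is integrable on $J$. If $J$ is unbounded, the constant is zero. If $J$ has a finite left endpoint $a$, both functions vanish there, so the integral of the Wronskian over $(a,a+\varepsilon)$ is $o(\varepsilon)$, and the constant is zero again.

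We will show that
\begin{equation}\label{eq:limit}
L^2\bigl(\lambda_k(\Omega_j)-\pi^2\bigr)\to\mu_k\qquad(k=1,2,3).
\end{equation}
Then $\Theta(\Omega_j)\to(\mu_3-\mu_2)/(\mu_2-\mu_1)\in(0,\infty)$, and the proposition follows.

\subsection{Upper bound for $\lambda_k$}

For $v\in C_c^\infty(J)$ and large $j$, use the trial function
\[
u(x,y)=L^{-1/2}v(x/L)\sqrt{2/h}\,\sin\frac{\pi(y-y_-)}{h}\ \in H^1_0(\Omega).
\]
The functions $y_-$ and $1-y_+$ are convex and nonnegative. Their sum $1-h$ is $O(L^{-2})$ when $x/L$ stays in a compact subinterval of $J$. Hence $y_\pm'=O(L^{-3})$ on the support of $u$. Integrating in $y$, we obtain $\int u^2=\int v^2$ and
\[
L^2\int_\Omega\bigl(|\nabla u|^2-\pi^2u^2\bigr)=\int\bigl(v'^2+U_jv^2\bigr)\,d\xi+o(1)=\mathcal E(v)+o(1).
\]
This is uniform on bounded subsets of any finite-dimensional subspace of $C^\infty_c(J)$. The min-max principle gives $\limsup L^2(\lambda_k-\pi^2)\le\mu_k$.

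\subsection{Lower bound for $\lambda_k$}

Let $u$ be a unit vector in the span of the first $k$ eigenfunctions, and put
\[
v(\xi)=(2L)^{1/2}\int_0^1u(L\xi,y)\sin\pi y\,dy .
\]
For almost every $x$, the sine expansion on $(0,1)$ and the Poincar\'e inequality on $(y_-,y_+)$ give, respectively,
\begin{align*}
\int_0^1(u_y^2-\pi^2u^2)\,dy&\ge3\pi^2\Bigl(\int_0^1u^2\,dy-L^{-1}v(x/L)^2\Bigr)\ge0,\\
\int_0^1(u_y^2-\pi^2u^2)\,dy&\ge U(x)\int_0^1u^2\,dy\ge U(x)\,L^{-1}v(x/L)^2 .
\end{align*}
Also $\int u_x^2\ge L^{-2}\int v'^2$. Since $\lambda_k-\pi^2=O(L^{-2})$ by the upper bound, we obtain
\begin{equation}\label{eq:lower}
\int v^2=1-O(L^{-2}),\qquad\int\bigl(v'^2+U_jv^2\bigr)\,d\xi\le L^2(\lambda_k-\pi^2).
\end{equation}

Choose a subsequence that realizes $\liminf L^2(\lambda_k-\pi^2)$. By \eqref{eq:confine} and \eqref{eq:lower}, we may assume that the functions $v$ obtained from the first $k$ eigenfunctions converge weakly in $H^1(\R)$, locally uniformly, and in $L^2(\R)$. Their limits are orthonormal, and they vanish outside $J$ by Fatou's lemma. By lower semicontinuity, $\mathcal E\le\liminf L^2(\lambda_k-\pi^2)$ on the unit sphere of their span. Hence $\mu_k\le\liminf L^2(\lambda_k-\pi^2)$. This proves \eqref{eq:limit} and Proposition~\ref{prop:thin}.\qed

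\section{Proof of Theorems \ref{thm:unique} and \ref{thm:gap}}

For $K\in\mathcal K$, define
\[
Z(K):=\{G\in\mathcal P:\lambda_2(K,G)=\lambda_3(K,G)=1\}.
\]
By \eqref{eq:change} and scaling, Theorem~\ref{thm:unique} says that $Z(K)$ is a single point that depends continuously on $K$.

\medskip
\textbf{Steps of the proof}
\begin{description}
\item[Step 1:] Each point of $Z(K)$ is isolated and persists when $K$ is perturbed.
\item[Step 2:] The number of points of $Z(K)$ does not depend on $K$, and it equals one for the disk.
\item[Step 3:] The local estimate from Step 1 and Proposition~\ref{prop:thin} give \eqref{eq:gap}.
\end{description}

\subsection{Step 1: Local structure of $Z(K)$}

\begin{lemma}\label{lem:local}
Let $G_0\in Z(K_0)$. There is $c>0$ with the following property. If $\mathcal B$ is a sufficiently small closed ball centered at $G_0$, and $K$ is sufficiently close to $K_0$ (depending on $\mathcal B$), then $Z(K)\cap\mathcal B$ is a single point $G(K)$, and
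\begin{equation}\label{eq:cone}
\max_{k=2,3}|\lambda_k(K,G)-1|\ge c\,|G-G(K)|\qquad(G\in\mathcal B).
\end{equation}
\end{lemma}

\begin{proof}
We use the operator norm for matrices. By Corollary~\ref{cor:iso}, $\lambda_4(K_0,G_0)>1$. So Lemma~\ref{lem:cont} provides a continuous orthonormal basis $e_1,e_2$ near $(K_0,G_0)$. The matrix
\[
N(K,G)=\bigl(a_G(e_i,e_j)\bigr)_{i,j}
\]
is continuous and has eigenvalues $\lambda_2(K,G)$ and $\lambda_3(K,G)$. Let $Q$ be the isomorphism \eqref{eq:Q} at $(K_0,G_0)$.

Suppose that $G'\in Z(K)$, with corresponding basis $e_1',e_2'$. As in the difference quotient formula of Endo and Liu \cite{EL2}, we test each eigenvalue equation against the other basis:
\[
a_G(e_i,e_j')=\sum_lN_{il}\langle e_l,e_j'\rangle,\qquad a_{G'}(e_i,e_j')=\langle e_i,e_j'\rangle .
\]
Subtracting gives
\[
\bigl(N(K,G)-I\bigr)\bigl(\langle e_i,e_j'\rangle\bigr)_{i,j}=\Bigl(\int(G-G')\nabla e_i\cdot\nabla e_j'\,dx\Bigr)_{i,j}.
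\]
As $(K,G,G')\to(K_0,G_0,G_0)$, both bases converge in $H^1(\R^2)$ to the basis at $(K_0,G_0)$. Hence $N(K,G)-I=Q(G-G')+o(|G-G'|)$. Since $Q$ is invertible, we have
\begin{equation}\label{eq:linear}
\bigl|N(K,G)-I-Q(G-G')\bigr|\le\tfrac12\,|Q(G-G')|
\end{equation}
whenever $K$ is near $K_0$, $G\in\mathcal B$ and $G'\in Z(K)\cap\mathcal B$. This shows that $Z(K)\cap\mathcal B$ has at most one point, and that such a point satisfies \eqref{eq:cone}.

For existence, apply \eqref{eq:linear} with $K=K_0$ and $G'=G_0$. By continuity, for $K$ near $K_0$,
\[
|N(K,G)-I-Q(G-G_0)|<|Q(G-G_0)|\qquad(G\in\partial\mathcal B).
\]
So the map $G\mapsto N(K,G)-I$ has Brouwer degree $\pm1$ on $\mathcal B$, and it has a zero there.
\end{proof}

\subsection{Step 2: Deformation to the disk}

Let $K_j\to K_0$ in $\mathcal K$ and $G_j\in Z(K_j)$. By Proposition~\ref{prop:thin}, $\eta(G_j^{-1/2}K_j)>\eta_0$. For large $j$ the domains $K_j$ lie between two fixed disks, so the condition numbers of the $G_j$ are bounded. The normalization $\lambda_2(K_j,G_j)=1$ then confines $G_j$ to a compact subset of $\mathcal P$. By Lemma~\ref{lem:cont}, every limit point of $G_j$ belongs to $Z(K_0)$.

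In particular $Z(K_0)$ is compact, and so it is finite by Lemma~\ref{lem:local}. Surround its points by small disjoint balls. For $K$ near $K_0$, each ball contains exactly one point of $Z(K)$, and by the preceding paragraph there are no other points. Thus the cardinality of $Z(K)$ is locally constant. The space $\mathcal K$ is connected, through the paths $(1-t)K_0+tK_1$, so the cardinality is constant.

Now let $K$ be a disk. The finite set $Z(K)$ is invariant under conjugation by rotations, so it consists of multiples of the identity. Since $\lambda_2=\lambda_3$ on a disk, exactly one multiple belongs to it.

Therefore $Z(K)$ is a single point $G(K)$ for every $K$, and $G(K)$ is continuous by Lemma~\ref{lem:local}. Taking $S_K$ to be the positive multiple of $G(K)^{-1/2}$ with determinant one proves Theorem~\ref{thm:unique}.\qed

\begin{proof}[Proof of Corollary \ref{cor:sym}]
Here $S_\Omega=I$. If $A\Omega+b=\Omega$, then $A\Omega$ has a double second eigenvalue, so $A=tO$. Comparing areas gives $t=1$.

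An affine image of a regular polygon has an affine automorphism that permutes its vertices cyclically. If this map is an isometry, the polygon is regular. This covers triangles and parallelograms. The same argument applies to the affine involution exchanging the legs of a trapezoid, and to the affine automorphisms of an ellipse, which act transitively on its boundary.
\end{proof}

\subsection{Step 3: Estimation of the second gap}

Suppose first that $\eta(\Omega)\le\eta_0/2$. By Proposition~\ref{prop:thin},
\[
\eta_0<\eta(S_\Omega\Omega)\le(s_+/s_-)\,\eta(\Omega).
\]
Hence $1/2<\delta(\Omega)<1$, and \eqref{eq:gap} follows from the same proposition.

The domains with $\eta\ge\eta_0/2$ form a compact family up to similarity, by the Blaschke selection theorem. If \eqref{eq:gap} failed, there would be a sequence $K_j\to K_0$ in $\mathcal K$, normalized by $\lambda_2(K_j)=1$, such that $\delta(K_j)>0$ and $\Theta(K_j)/\delta(K_j)$ tends to $0$ or $\infty$. The functions $\Theta$ and $\delta$ are continuous and have the same zeros. So $\delta(K_0)=0$, which means that $G(K_0)=I$.

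Applying \eqref{eq:cone} with $G=I$ gives
\[
\lambda_3(K_j)-1\ge c\,|I-G(K_j)|\ge c'\,\delta(K_j)
\]
for large $j$ and some $c'>0$. The last inequality holds because the eigenvalues of $G(K_j)$ tend to $1$ and have ratio $(1-\delta(K_j))^2$. In the other direction, the min-max principle gives
\[
s_-^2\,\lambda_k(S_KK)\le\lambda_k(K)\le s_+^2\,\lambda_k(S_KK),
\]
and therefore $\lambda_3(K_j)\le(1-\delta(K_j))^{-2}$. Finally, $\lambda_2(K_j)-\lambda_1(K_j)$ has a positive limit. Thus $\Theta(K_j)/\delta(K_j)$ is bounded away from $0$ and $\infty$. This contradiction proves Theorem~\ref{thm:gap}.\qed

\section{Conclusion}

The map $\Omega\mapsto S_\Omega\Omega$ is a continuous bijection from the affine classes of planar convex domains onto the similarity classes with a double second eigenvalue. For example, the convex $n$-gons with $\lambda_2=\lambda_3$ form a family with $2n-6$ parameters. For each ratio of the parallel sides, exactly one trapezoid has this property, up to similarity. For $n=3$ the family is a single point, which is Conjecture~\ref{conj}, and \eqref{eq:gap} gives the order of $\lambda_3-\lambda_2$ for all triangles, from nearly equilateral to nearly degenerate.

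The constant in \eqref{eq:gap} comes from compactness and is not explicit. Our proof also depends on the cyclic order of the boundary. We do not know whether every convex body in $\R^d$, $d\ge3$, has exactly one affine image, up to similarity, whose second eigenvalue has multiplicity $d$.

\appendix
\section{Boundary behavior and continuity of eigenfunctions}

\begin{proof}[Proof of Lemma \ref{lem:quot}]
We use the boundary Harnack principle \cite[Thm.~7.9]{JK}: if two positive harmonic functions in a bounded Lipschitz domain vanish continuously on a relatively open part of the boundary, then their ratio extends continuously to that part.

The functions $F=u(x)e^{\sqrt{\lambda_2}z}$ and $F_1=u_1(x)e^{\sqrt{\lambda_1}z}$ are harmonic in the convex cylinder $\Omega\times(-1,1)$ and vanish on its lateral boundary. The harmonic functions with boundary values $\max(\pm F,0)+F_1$ are positive and vanish on the lateral boundary, and their difference is $F$. Hence $F/F_1$ extends continuously to $\overline\Omega\times\{0\}$, where it equals $f$.

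If $w\in H^2(\Omega)\cap H^1_0(\Omega)$ is nonnegative near a boundary point $p$, then $\partial_\nu w\le0$ almost everywhere near $p$. To see this, write the boundary locally as a Lipschitz graph. On almost every vertical line, $w$ is $C^1$ up to the boundary, and its derivative there is the trace of the vertical derivative. Apply this observation to $u_1$ and to $\varepsilon u_1\pm(u-f(p)u_1)$. We obtain
\[
|\partial_\nu u-f(p)\,\partial_\nu u_1|\le\varepsilon|\partial_\nu u_1|
\]
almost everywhere near $p$. Since $p$ and $\varepsilon$ are arbitrary and $f$ is continuous, (i) follows.

Suppose that the normal derivative of an eigenfunction vanishes almost everywhere on an arc. Its extension by zero then solves the Helmholtz equation across the arc, so it is analytic there and vanishes identically, a contradiction. Applied to $u_1$, this gives the positivity of $\sigma$. Applied to $u$, it gives (ii).

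By Courant's theorem, the sets $\{u>0\}$ and $\{u<0\}$ are connected. Near a boundary point where $f\ne0$, the function $u$ has the sign of $f$. Four points as in (iii) would therefore be joined in pairs by two disjoint curves in $\Omega$ with interlacing endpoints. This contradicts the Jordan curve theorem.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:cont}]
Let $(K_j,G_j)\to(K,G)$, and put the origin in $K$. There are $\varepsilon_j\to0$ such that
\[
(1-\varepsilon_j)K\subset K_j\subset(1+\varepsilon_j)K,\qquad (1-\varepsilon_j)G\le G_j\le(1+\varepsilon_j)G .
\]
So the eigenvalues converge, by monotonicity and scaling.

Normalized $k$-th eigenfunctions are bounded in $H^1(\R^2)$ and supported in a fixed ball. Along a subsequence they converge weakly in $H^1$ and strongly in $L^2$. The limit vanishes outside $\overline K$, so it belongs to $H^1_0(K)$. Testing against $C_c^\infty(K)$ shows that it is an eigenfunction for $\lambda_k(K,G)$. The energies converge, so the convergence is strong in $H^1(\R^2)$.

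Where $\lambda_1<\lambda_2\le\lambda_3<\lambda_4$, it follows that the orthogonal projection of a fixed $L^2$ function onto the span of the second and third eigenfunctions is continuous in $H^1(\R^2)$. Project a basis chosen at one point and apply the Gram--Schmidt process.
\end{proof}

\end{document}
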